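\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\g{\gamma}
\def\k{\kappa}
\def\d{\delta}
\def\La{\Lambda}
\def\RR{\mathcal R}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Modified scattering for the Klein--Gordon equation in 1d below the cubic power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Klein--Gordon equation on the line with the defocusing nonlinearity $|u|^{p-1}u$, $8/3\le p<3$, and prove that all small, compactly supported solutions in $H^3\times H^2$ decay at the linear rate $t^{-1/2}$. This extends the small data theory of Delort and of Lindblad and Soffer below the critical power $p=3$. We also prove modified scattering, with an explicit phase correction that grows like $t^{(3-p)/2}$. The data are not required to be analytic, and the amplitude of the solution is allowed to vanish.
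\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
A real scalar field of unit mass on the line, with a defocusing self-interaction of power $p>1$, evolves according to
\begin{equation}\tag{KG}\label{KG}
u_{tt}-u_{xx}+u+|u|^{p-1}u=0 .
\end{equation}
The energy
\[
E_0(u)=\int_\R \frac12\big(u_t^2+u_x^2+u^2\big)+\frac{|u|^{p+1}}{p+1}\,dx
\]
is conserved, so solutions are global. The question is how they behave as $t\to\infty$. Localized linear waves have size $t^{-1/2}$, so one expects the potential $|u|^{p-1}$ to have size $t^{-(p-1)/2}$. This is integrable in time when $p>3$, and small localized solutions are then asymptotically free. The failure of free scattering for low powers goes back to Glassey \cite{Gl}.

The critical case $p=3$ is well understood for small data. Delort \cite{De} proved sharp decay and found a logarithmic phase correction, for a large class of quasilinear equations with compactly supported data. Lindblad and Soffer \cite{LS} gave a short proof for the cubic equation. Compact support was removed by Hayashi and Naumkin \cite{HN} and by Stingo \cite{St}. In two dimensions the critical nonlinearity $|u|u$ is not a polynomial, and Masaki and Segata \cite{MS} solved the final state problem by expanding it in a Fourier series.

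For $p<3$ the time integral of the potential grows like a power of $t$. The arguments of \cite{De,LS} then control data of size $\e$ only up to times of order $\e^{-2(p-1)/(3-p)}$. Kowalczyk, Martel and Mu\~noz \cite{KMM} proved that the local energy of small odd solutions tends to zero, without a rate. To our knowledge, neither the sharp decay nor the asymptotic form of small solutions has been established for any $p<3$.

There has been recent progress on the final state problem for the Schr\"odinger equation. Kawamoto and Mizutani constructed modified wave operators for large data in the one dimensional defocusing case, at the cubic power \cite{KM1} and below it \cite{KM2}. Shen and Wu \cite{SW} treated all subcritical long range powers, for a class of small non-vanishing final data. In these works the asymptotic profile is prescribed. Moreover, the Schr\"odinger nonlinearity is gauge invariant and generates no harmonics.

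Here we study the initial value problem for \eqref{KG} in an interval of powers below $3$.

\subsection{The main theorem}
Inside the light cone we use the coordinates
\[
t=s\cosh y,\qquad x=s\sinh y ,
\]
and we set
\[
\g:=\frac{p-1}{2},\qquad a:=\frac1{2\pi}\int_0^{2\pi}|\cos\theta|^{p+1}\,d\theta .
\]
The equation is autonomous, so the initial time can be chosen freely.

\begin{theo}\label{main}
Let $8/3\le p<3$ and $R\ge1$. There are $\e_0,C>0$ with the following property. Let $u_0,u_1$ be real-valued and supported in $[-R,R]$, with
\[
0<\e:=\|u_0\|_{H^3}+\|u_1\|_{H^2}\le\e_0 ,
\]
and let $u$ solve \eqref{KG} with $(u,u_t)=(u_0,u_1)$ at $t=R+1$.

\begin{itemize}
\item[(i)] (Sharp decay) For all $t\ge R+1$,
\[
\|u(t)\|_{L^\infty}\le C\e\,t^{-1/2}.
\]

\item[(ii)] (Modified scattering) There is a continuous function $W:\R\to\C$, with $|W(y)|\le C\e(\cosh y)^{-1/2}$, such that the following holds. Define
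\begin{equation}\label{profile}
u_\infty(t,x):=s^{-1/2}\Re\Big[W(y)\exp\Big(-is-\frac{2ia}{3-p}\,|W(y)|^{p-1}s^{\frac{3-p}2}\Big)\Big]
\end{equation}
for $|x|<t$, and $u_\infty:=0$ otherwise. Then
\begin{equation}\label{unif}
\lim_{t\to\infty}t^{1/2}\|u(t)-u_\infty(t)\|_{L^\infty}=0 .
\end{equation}
For $s$ large enough one also has $|u-u_\infty|\le C\e s^{-1/2-1/40}$. Finally,
\begin{equation}\label{enid}
E_0(u)=\frac12\int_\R|W(y)|^2\cosh y\,dy .
\end{equation}
\end{itemize}
\end{theo}

\begin{rem}
By \eqref{enid}, $W$ does not vanish identically. Hence the rate in (i) is optimal for every solution covered by the theorem.
\end{rem}

\begin{rem}
We do not expect the exponent $8/3$ to be optimal. A formal computation suggests that \eqref{profile} is the correct profile for $2<p<3$. We prove nothing for $p<8/3$, for the focusing sign, or for data without compact support.
\end{rem}

\subsection{Main ideas in the proof}
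After dividing $u$ by $\e s^{-1/2}$, one obtains an equation whose nonlinearity has the coefficient $\k=\e^{2\g}s^{-\g}$. Even if the new unknown is bounded, the standard energy estimate for its derivatives loses a factor $\exp(C\int\k\,ds)$. This factor grows faster than any power of $s$.

\subsubsection{Growing norms and a uniform norm}
Our scheme is the one used by Ionescu and Pusateri \cite{IP} for two dimensional gravity waves. The norms built on vector fields are allowed to grow. A normal form in the sense of Shatah \cite{Sh} isolates the resonant part of the nonlinearity, which only rotates the phase. One further norm, which does not see this rotation, is controlled uniformly in time, and it gives the sharp decay needed in the energy estimates.

In our case the vector field is the Lorentz boost $\partial_y$, as in \cite{Kl,De,LS}. If $U$ denotes the complex amplitude after the normal form, the uniform norm is $\|\partial_y|U|^{1+\g}\|_{L^2}$. Unlike in \cite{IP}, it has to be made part of the energy. For the defocusing sign, the non-integrable terms cancel in the derivative of a positive combination of
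\[
\frac{1}{\k s^2}\|U_{yy}\|_{L^2}^2\qquad\text{and}\qquad\big\|\partial_y|U|^{1+\g}\big\|_{L^2}^2 .
\]
This cancellation is due to Kawamoto and Mizutani \cite{KM1}, for the Schr\"odinger equation linearized at a prescribed profile. We use it along the unknown solution.

\subsubsection{Parametric resonances}
The second difficulty has no counterpart for the Schr\"odinger equation or for the cubic power. The potential $|u|^{p-1}$ contains all the even harmonics $e^{-2ins}$. A perturbation with frequency $k$ in $y$ oscillates at a rate $\La\approx(1+k^2/s^2)^{1/2}$, which decreases to $1$. It is therefore in parametric resonance each time $\La$ crosses an integer $n\ge2$, and no bounded normal form removes these interactions.

We remove them outside the windows $|\La-n|\le s^{-2/5}$. Inside the windows we absorb them with a bounded Fourier weight that decreases at each crossing. This device is a frequency version of Alinhac's ghost weight \cite{Al}. Time-dependent Fourier weights adapted to resonant times also appear in the work of Bedrossian and Masmoudi \cite{BM}.

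\subsubsection{Plan of the paper}
Section \ref{strategy} sets up the bootstrap and states the main propositions. Section \ref{proofmain} deduces Theorem \ref{main} from them. The normal form is analyzed in section \ref{secnf}, the energy in section \ref{secen}, and the region near the light cone in section \ref{seccone}. Appendix \ref{app} contains the kernel and commutator bounds.

\section{Strategy of the proof}\label{strategy}

From now on $5/6\le\g<1$. We write $\|\cdot\|_q$ for the norm of $L^q(\R_y)$ and $\ip fg:=\Re\int f\bar g\,dy$. Fourier multipliers in $y$ are identified with their symbols, which are functions of $(s,k)$. Given $F:\C\to\C$, we denote its real differential by $DF$.

\subsection{Hyperbolic coordinates and the initial stage}
Let $N(v):=|v|^{2\g}v$. Since $N\in C^2$, the solution stays in $H^3\times H^2$. It is supported in $\{t-|x|\ge1\}=\{s\ge e^{|y|}\}$. Put $u=\e s^{-1/2}v$ and $s_0:=R+1$. For $s\ge s_0$,
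\begin{equation}\label{eqv}
v_{ss}+\La^2v+\k N(v)=0,\qquad \k:=\e^{2\g}s^{-\g},\qquad \La:=\Big(1+\frac{k^2+1/4}{s^2}\Big)^{1/2}.
\end{equation}
Let $L:=\La-1$ and $d:=-\La_s/\La=(1-\La^{-2})/s$. The unknown $\psi:=v+i\La^{-1}v_s$ belongs to $C_sH^3\cap C^1_sH^2$ and solves
\begin{equation}\label{eqpsi}
\psi_s=-i\La\psi-i\k\La^{-1}N(\Re\psi)+id\,\Im\psi .
\end{equation}
The energy density of \eqref{eqv} satisfies
\begin{equation}\label{density}
\varrho:=v_s^2+\frac{v_y^2}{s^2}+\Big(1+\frac1{4s^2}\Big)v^2+\frac{2\k|v|^{p+1}}{p+1},\qquad \varrho_s\le\frac{2}{s^2}\,\partial_y(v_sv_y).
\end{equation}

\begin{pro}[Initial stage]\label{proinit}
There is $c_0>0$, depending only on $p$ and $R$, such that if $s_1$ is defined by $\k(s_1)s_1=c_0$, then
\[
\sup_{s_0\le s\le s_1}\|\La\psi\|_{H^2}+\sup_{s\ge s_0}\int_\R\varrho\,dy\lesssim1 .
\]
\end{pro}

\begin{proof}
On the part of the support where $s\le s_0$ we have $t\le s_0^2$. The usual energy estimates for $u,\partial u,\partial^2u$ on this compact region give $|u|\lesssim\e$ there, and $\|v(s_0)\|_{H^3}+\|v_s(s_0)\|_{H^2}\lesssim1$.

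The bound on $\int\varrho$ now follows from \eqref{density}. Since $\La$ decreases in $s$, the quantity $Y=\|\La\psi\|_{H^2}$ satisfies $Y'\le C\k Y^p$. As $\int_{s_0}^{s_1}\k\,ds\le c_0/(1-\g)$, it stays bounded on $[s_0,s_1]$ if $c_0$ is small.
\end{proof}

Note that $s_1\to\infty$ as $\e\to0$, and that
\begin{equation}\label{kappa}
c_0s^{-1}\le\k\le s^{-5/6}\qquad\text{for } s\ge s_1 .
\end{equation}

\subsection{The main a priori assumptions}
We split $N(\Re z)=N_0(z)+N_*(z)$, where
\begin{equation}\label{N0}
N_0(z):=\frac1{2\pi}\int_0^{2\pi}e^{i\theta}N\big(\Re(e^{-i\theta}z)\big)\,d\theta=a|z|^{2\g}z ,
\end{equation}
and we define
\[
b(z):=\frac{i}{2\pi}\int_0^{2\pi}\theta e^{i\theta}N_*(e^{-i\theta}z)\,d\theta .
\]
The functions $N_0,N_*,b$ are homogeneous of degree $p$ and locally of class $C^{2,2\g-1}$. Expanding in a Fourier series in $\arg z$, one checks that
\begin{equation}\label{homol}
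Db(z)(-iz)+ib(z)=iN_*(z).
\end{equation}

Fix an even function $\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $\Pi:=\varphi(k/s^{4/5})$. Our main unknowns are
\[
U:=\psi+\k\Pi b(\psi),\qquad X:=\frac{U_{yy}}{\k^{1/2}s},\qquad f:=a|U|^{2\g}.
\]
The quantity to be controlled uniformly is
\begin{equation}\label{defQ}
Q:=2a\g\int_\R|U|^{2\g-2}\big(\Re(\bar UU_y)\big)^2dy=\frac{2a\g}{(1+\g)^2}\big\|\partial_y|U|^{1+\g}\big\|_2^2 .
\end{equation}
We also introduce the time-dependent norm
\[
\|w\|_*:=\|w\|_2+\frac{\|w_y\|_2}{\k s}+\frac{\|w_{yy}\|_2}{\k^{1/2}s}.
\]
The bootstrap assumption is that, for a large constant $A$ and some $T>s_1$,
\begin{equation}\label{boot}
\sup_{s\in[s_1,T]}\big(\|\psi\|_\infty+\|\psi\|_*+Q^{1/2}\big)\le A .
\end{equation}
Implicit constants may depend on $p$, $R$ and $A$. The constants $C_1,C_2$ depend only on $p$ and $R$. We always take $\e$ small in terms of $A$, and $o(1)$ denotes a quantity that tends to $0$ as $\e\to0$, uniformly in $s$ and $T$.

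\subsection{The main propositions}
The first proposition gives the equations satisfied by $U$ and $X$.

\begin{pro}[Normal form]\label{pronf}
Assume \eqref{boot}. Then, on $[s_1,T]$,
\begin{gather}
\|U-\psi\|_*+\|U-\psi\|_\infty+\|U_s+iU\|_\infty\lesssim\k,\label{nf1}\\
\|U_y\|_\infty\lesssim\k^{3/4}s,\qquad \|f_y\|_2\lesssim s^{1/30}.\label{nf2}
\end{gather}
Moreover,
\begin{equation}\label{eqU}
U_s+i(1+\k f)U=\RR_0=-iLU+\RR_1,\qquad\|\RR_0\|_2\lesssim s^{-17/12},\quad\|\partial_y\RR_1\|_2\lesssim s^{-21/20},
\end{equation}
and
\begin{equation}\label{eqX}
X_s+i\La X=-\frac{2-\g}{2s}X+id\,\Im X-i\k\La^{-1}\Big[\frac{N_0(U)_{yy}}{\k^{1/2}s}+(1-\Pi)\,DN_*(U)X\Big]+\RR_2,
\end{equation}
with $\|\RR_2\|_2\lesssim s^{-31/30}$. In particular, $\|X_s+i\La X\|_2\lesssim\k$.
\end{pro}

The next proposition is the main step.

\begin{pro}[Energy estimate]\label{proen}
Assume \eqref{boot}. Then
\[
\sup_{[s_1,T]}\big(\|X\|_2^2+Q\big)+\int_{s_1}^T\|X\|_2^2\,\frac{ds}s\le C_1 .
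\]
\end{pro}

The last proposition converts decay in $s$ into decay in $t$.

\begin{pro}[Decay near the light cone]\label{procone}
Assume \eqref{boot} with $T=\infty$. There is a function $\vartheta$ with $0\le\vartheta\lesssim1$ and $\vartheta(y)\to0$ as $|y|\to\infty$, such that for all $s\ge s_0$ and $y\in\R$,
\begin{equation}\label{cone}
\int_{y-2}^{y+2}\varrho(s,y')\,dy'\lesssim e^{-(2+\g)|y|},\qquad |v(s,y)|\le\vartheta(y)e^{-|y|/2}.
\end{equation}
The second bound also holds for $U(s,y)$ when $s\ge\max(s_1,e^{|y|})$.
\end{pro}

\section{Proof of the main Theorem}\label{proofmain}

\subsection{Closing the bootstrap}
Assume \eqref{boot}. Applying $\|w\|_\infty^2\le2\|w\|_2\|w_y\|_2$ to $w=|U|^{1+\g}$ gives
\[
\|U\|_\infty^{2+\g}\le C\|U\|_2Q^{1/2}
\]
with an absolute constant. By Propositions \ref{proinit} and \ref{proen} and by \eqref{nf1}, $\|U\|_\infty$ is therefore bounded independently of $A$.

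Next we differentiate \eqref{eqU} in $y$. The operators $i\La$ and $i\k f$ are skew-adjoint, so
\[
\frac d{ds}\|U_y\|_2\le\k\|f_yU\|_2+\|\partial_y\RR_1\|_2\le C\k\|U\|_\infty^\g Q^{1/2}+O(s^{-21/20}).
\]
Since $\int_{s_1}^s\k\le\k s/(1-\g)$ and $\k s\ge c_0$, the ratio $\|U_y\|_2/(\k s)$ is also bounded independently of $A$.

Using \eqref{nf1} again, we conclude that the left-hand side of \eqref{boot} is at most $C_2$. By Proposition \ref{proinit} the same bound holds at $s=s_1$, after enlarging $C_2$. We fix $A=2C_2$. By continuity, \eqref{boot} holds with $T=\infty$ when $\e$ is small.

Part (i) now follows from \eqref{cone}, because $se^{|y|}\ge t$. The region $s\le s_0$ was treated in the proof of Proposition \ref{proinit}.

\subsection{Modified scattering}
Let $\Theta:=s+\int_{s_1}^s\k f$ and $w:=e^{i\Theta}U$. By \eqref{eqU}, \eqref{nf2} and \eqref{kappa}, for $s_1\le s\le s'\le2s$,
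\[
\|w(s')-w(s)\|_2+\|f(s')-f(s)\|_2\lesssim s^{-5/12},\qquad\|w_y(s)\|_2\lesssim s^{1/5},\qquad\|f_y(s)\|_2\lesssim s^{1/30}.
\]
Here we used $f=a|w|^{2\g}$, with $2\g>1$ and $w$ bounded. We interpolate and sum over dyadic intervals. This gives a continuous limit $w_\infty$ such that, with $f_\infty:=a|w_\infty|^{2\g}$,
\[
\|w(s)-w_\infty\|_\infty\lesssim s^{-13/120},\qquad\|f(s)-f_\infty\|_\infty\lesssim s^{-23/120}.
\]
Thus $\k\|f-f_\infty\|_\infty\lesssim s^{-1-1/40}$. It follows that $\Theta-s-\k sf_\infty/(1-\g)$ converges uniformly, at the rate $s^{-1/40}$, to a real function $\Theta_\infty$.

Set $W:=\e w_\infty e^{-i\Theta_\infty}$. Since $v=\Re U+O(\k)$, we obtain
\[
|u-u_\infty|\lesssim\e s^{-1/2-1/40}\qquad\text{for } s\ge s_1 .
\]
Proposition \ref{procone} gives $|W(y)|\le\e\vartheta(y)e^{-|y|/2}$. Hence $t^{1/2}(|u|+|u_\infty|)\le2\e\vartheta(y)$ for large $t$. We use this bound for $|y|$ large and the previous one for $|y|$ bounded, and \eqref{unif} follows.

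Finally, the solution vanishes near the light cone, so the energy equals its flux through each hyperbola:
\[
E_0(u)=\frac12\int_\R\Big[\Big(u_s^2+\frac{u_y^2}{s^2}+u^2+\frac{2|u|^{p+1}}{p+1}\Big)\cosh y-\frac{2u_su_y}{s}\sinh y\Big]s\,dy .
\]
By the first bound in \eqref{cone}, the contribution of $|y|\ge Y$ is $O(e^{-(1+\g)Y})$, uniformly in $s$. As $s\to\infty$, the functions $v_y/s$ and $v+iv_s-U$ tend to $0$ in $L^2$, by \eqref{boot}, \eqref{nf1} and \eqref{Lbounds} below. Also $\e|U|\to|W|$ uniformly. This proves \eqref{enid}. \qed

\section{Proof of Proposition \ref{pronf}: normal forms}\label{secnf}

\subsection{Consequences of the a priori assumptions}
We use \eqref{kappa} throughout; note that it gives $\k^{5/4}s\le1$. If $\|w\|_*\lesssim1$, interpolation yields
\begin{equation}\label{lip}
\|w_y\|_\infty\lesssim\k^{3/4}s,\qquad\big\||w_y|^2\big\|_2\lesssim\k^{7/4}s^2\le\k^{1/2}s .
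\end{equation}
We have $L\lesssim\min\big(\langle k\rangle^2s^{-2},\langle k\rangle s^{-1}\big)$, and so
\begin{equation}\label{Lbounds}
\|Lw\|_2\lesssim\k^{1/2}s^{-1},\qquad\|Lw_y\|_2\lesssim\k^{1/2},\qquad\|Lw\|_\infty\lesssim\k .
\end{equation}
The same bounds hold with $1-\La^{-1}$ or $sd$ in place of $L$, since these symbols are at most $2L$.

Below, $F$ denotes any of $N\circ\Re$, $N_0$, $N_*$, $b$. By the chain rule and \eqref{lip},
\[
\|F(\psi)\|_*+\|F(\psi)\|_\infty\lesssim1 .
\]
This gives the bounds on $U-\psi$ in \eqref{nf1}. Consequently the estimates above also apply to $U$ and $F(U)$.

Let $r:=\psi_s+i\psi$. From \eqref{eqpsi}, \eqref{Lbounds} and Lemma \ref{lemapp}(i),
\begin{equation}\label{rbounds}
\|r\|_2+\|r\|_\infty\lesssim\k,\qquad\|r_y\|_2\lesssim\k^{1/2}+\k^2s\lesssim\k^{1/2}.
\end{equation}
The operators $\Pi$ and $s\Pi_s$ are bounded on $L^2$ and on $L^\infty$. Hence $\|U_s+iU\|_\infty\lesssim\k$, which completes \eqref{nf1}.

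The first bound in \eqref{nf2} is contained in \eqref{lip}. For the second we write
\[
|f_y|\lesssim|U|^{2\g-1}\big||U|_y\big|\lesssim\big|\partial_y|U|^{1+\g}\big|^{2-1/\g}\,|U_y|^{1/\g-1}.
\]
H\"older's inequality then gives $\|f_y\|_2\lesssim(\k s)^{1/\g-1}\le s^{1/30}$.

\subsection{The reduced equation}
By \eqref{eqpsi} and \eqref{homol},
\begin{equation}\label{reduced}
U_s=-i\La U-i\k\La^{-1}\big[N_0(U)+(1-\Pi)N_*(U)\big]+id\,\Im U+\RR ,
\end{equation}
where $\RR=T_1+T_2+T_3+T_4$ and
\begin{align*}
T_1&=i\k\Pi\big[(1-\La^{-1})N_*(\psi)+Lb(\psi)\big],\\
T_2&=\k\Pi\big[Db(\psi)r\big],\\
T_3&=(\k\Pi)_s\,b(\psi)+id\,\Im(\psi-U),\\
T_4&=-i\k\La^{-1}\big[N_0(\psi)-N_0(U)+(1-\Pi)(N_*(\psi)-N_*(U))\big].
\end{align*}

\begin{lem}\label{lemR}
We have $\|\RR\|_2\lesssim\k^2$, $\|\RR_y\|_2\lesssim\k^{3/2}$, and $\|\RR_{yy}\|_2\lesssim\k s^{-1/5}\cdot\k^{1/2}s$.
\end{lem}

\begin{proof}
For $T_1$, the first two bounds follow from \eqref{Lbounds}. The third holds because $L\lesssim s^{-2/5}$ on the support of $\Pi$.

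For $T_2$, \eqref{rbounds} gives $\|Db(\psi)r\|_2\lesssim\k$ and $\|\partial_y(Db(\psi)r)\|_2\lesssim\k^{1/2}$. The second derivative costs a factor $s^{4/5}$, because of $\Pi$.

For $T_3$ we have $\|T_3\|_*\lesssim\k/s$, which is enough.

For $T_4$, \eqref{nf1} gives $\|F(\psi)-F(U)\|_2\lesssim\k$ and $\|\partial_y(F(\psi)-F(U))\|_2\lesssim\k^2s\le\k^{1/2}$. The H\"older continuity of $D^2F$ and \eqref{lip} give
\[
\|\partial_y^2(F(\psi)-F(U))\|_2\lesssim\k^{2\g-1}\cdot\k^{1/2}s .
\]
It remains to note that $\k^{2\g-1}\le s^{-5/9}$.
\end{proof}

Since $N_0(U)=fU$, equation \eqref{reduced} gives \eqref{eqU} with
\[
\RR_1=\RR+i\k(1-\La^{-1})N_0(U)-i\k\La^{-1}(1-\Pi)N_*(U)+id\,\Im U .
\]
For $j=0,1$ we have $\|\partial_y^j(1-\Pi)N_*(U)\|_2\lesssim s^{-4(2-j)/5}\k^{1/2}s$. Together with \eqref{Lbounds} and Lemma \ref{lemR}, this yields
\[
\|\RR_0\|_2\lesssim\k^{1/2}s^{-1}+\k^2+\k^{3/2}s^{-3/5}\lesssim s^{-17/12},\qquad\|\partial_y\RR_1\|_2\lesssim\k^{3/2}s^{1/5}\le s^{-21/20}.
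\]

To derive \eqref{eqX} we need the estimate
\begin{equation}\label{holder}
\big\|(1-\Pi)\,D^2F(U)(U_y,U_y)\big\|_2\lesssim s^{-1/5}\cdot\k^{1/2}s .
\end{equation}
By Plancherel's theorem, $\|(1-\Pi)w\|_2\lesssim\sup_{|z|\le s^{-4/5}}\|w(\cdot+z)-w\|_2$. For such $z$ we have $|z|\,\|U_y\|_\infty\lesssim s^{-17/40}$. The left-hand side of \eqref{holder} is therefore
\[
\lesssim s^{-\frac{17}{40}(2\g-1)}\big\||U_y|^2\big\|_2+s^{-\frac{17}{40}}\|U_{yy}\|_2 ,
\]
and \eqref{holder} follows because $2\g-1\ge2/3$.

We now differentiate \eqref{reduced} twice in $y$ and divide by $\k^{1/2}s$. Lemma \ref{lemR} and \eqref{holder} give \eqref{eqX}, with $\|\RR_2\|_2\lesssim\k s^{-1/5}\le s^{-31/30}$. \qed

\section{Proof of Proposition \ref{proen}: energy estimates}\label{secen}

\subsection{The harmonics and the weight}
Write $p|\cos\theta|^{2\g}=\sum_{n\in\mathbb Z}c_ne^{2in\theta}$. The only singularities of this function are of the type $|\theta|^{2\g}$, so $|c_n|\lesssim\langle n\rangle^{-1-2\g}$. In particular $\sum\langle n\rangle|c_n|<\infty$. Let
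\[
V_n:=c_n|U|^{2\g}(U/|U|)^{2n},
\]
with $V_n=0$ where $U=0$. Then $N'(\Re U)=\sum_nV_n$, and \eqref{N0} gives
\begin{equation}\label{expand}
2DN_0(U)X=V_0X+V_1\bar X,\qquad 2DN_*(U)X=\sum_{n\ne0}V_nX+\sum_{n\ne1}V_n\bar X .
\end{equation}
Since $2\g>1$, each $V_n$ is a $C^1$ function of $U$. By \eqref{nf1} and \eqref{nf2},
\begin{equation}\label{Vn}
\|V_n\|_\infty+\frac{\|\partial_sV_n+2inV_n\|_\infty}{\k}+\frac{\|\partial_yV_n\|_\infty}{\k^{3/4}s}\lesssim\langle n\rangle|c_n| .
\end{equation}

Set $\d:=s^{-2/5}$. Fix $q\in C_c^\infty(-1,1)$ with $0\le q\le1$ and $q=1$ on $[-1/2,1/2]$. Fix also a smooth nondecreasing function $\Phi$ that vanishes on $(-\infty,-2]$, is constant on $[2,\infty)$, and satisfies $\Phi'\ge1$ on $[-1,1]$. We define the multipliers
\[
q_n:=q\Big(\frac{\La-n}\d\Big),\qquad g:=\sum_{n\ge2}\frac1{n^2}\Phi\Big(\frac{\La-n}\d\Big),\qquad h:=\frac\La{\La+1},\qquad H:=h+g .
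\]
Then $1/2\le H\le C$ and $h_s\le0$. The symbol $g$ is supported in $\{\La\ge3/2\}$, where $\Pi=0$. If $n\ge2$ and $|\La-n|\le2\d$, then
\[
\partial_s\frac{\La-n}\d=\frac1{s\d}\Big(-\frac{\La^2-1}\La+\frac25(\La-n)\Big)\approx-\frac n{s\d}.
\]
Hence, for some $c>0$,
\begin{equation}\label{ghost}
H_s\le-\frac c{s\d}\sum_{n\ge2}\frac{q_n^2}n,\qquad|H_s|+|g_s|\lesssim\frac1{s\d}.
\end{equation}

Let $\alpha:=H\La^{-1}(1-\Pi)$. For a real even multiplier $m$ one has $2\ip{m\Im X}{\Im X}=\ip{mX}X-\ip{mX}{\bar X}$. Equation \eqref{eqX} therefore gives
\begin{equation}\label{dH}
\frac d{ds}\ip{HX}X=I_1+I_2+I_3+I_4+O(s^{-31/30}),
\end{equation}
where
\begin{align*}
I_1&=\ip{H_sX}X-\frac{2-\g}s\ip{HX}X+\ip{HdX}X-\ip{HdX}{\bar X},\\
I_2&=-2s^{-2}\ip{(\La+1)^{-1}U_{yy}}{iN_0(U)_{yy}},\\
I_3&=-2\k^{1/2}s^{-1}\ip{g\La^{-1}X}{iN_0(U)_{yy}},\\
I_4&=-\k\sum_{n\ne0}\ip{\alpha X}{iV_nX}-\k\sum_{n\ne1}\ip{\alpha X}{iV_n\bar X}.
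\end{align*}
Since $0\le d\le1/s$, \eqref{ghost} shows that
\begin{equation}\label{I1}
I_1\le-\frac{1-\g}{2s}\|X\|_2^2-\frac c{s\d}\sum_{n\ge2}\frac{\|q_nX\|_2^2}n-\ip{HdX}{\bar X}.
\end{equation}

\subsection{The resonant terms}
The following lemma is where the defocusing sign is used.

\begin{lem}\label{lemres}
We have $|I_2+Q'|\lesssim s^{-1-1/120}$.
\end{lem}

\begin{proof}
Let $\zeta:=U_y$. We integrate by parts and use $-s^{-2}\partial_y^2=(\La+1)L-(4s^2)^{-1}$ and $N_0(U)_y=f\zeta+f_yU$. This gives
\[
I_2=-2\ip{L\zeta}{if_yU}-2\ip{L\zeta}{if\zeta}+O(\k^2).
\]
By Lemma \ref{lemapp}(ii) and \eqref{nf2},
\[
|\ip{L\zeta}{if\zeta}|\lesssim s^{-2}\cdot s^{1/30}\cdot\k^{3/4}s\cdot\k^{1/2}s\le s^{-1-1/120}.
\]

Next, $Q=\int\pi(U,\zeta)\,dy$ with $\pi(z,w):=2a\g|z|^{2\g-2}(\Re\bar zw)^2$. This function is $C^1$ on $\C^2$ and is invariant under $(z,w)\mapsto e^{i\theta}(z,w)$. At the point $(U,\zeta)$,
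\[
D_w\pi\cdot\eta=2f_y\Re(\bar U\eta),\qquad|D_z\pi|\lesssim|f_y||\zeta| .
\]
By \eqref{eqU},
\[
U_s=-i(1+\k f)U+\RR_0,\qquad\zeta_s=-i(1+\k f)\zeta-i\k f_yU-iL\zeta+\partial_y\RR_1 .
\]
The two terms containing $1+\k f$ cancel in $Q'$, by the invariance of $\pi$. The term $-i\k f_yU$ does not contribute, because $\Re(\bar U\,iU)=0$. Since $\|f_yU\|_2\lesssim1$, we obtain
\[
Q'=2\ip{L\zeta}{if_yU}+O\big(\|\partial_y\RR_1\|_2+\|f_y\|_2\|\zeta\|_\infty\|\RR_0\|_2\big).
\]
The first term cancels the first term of $I_2$. The error is
\[
O\big(s^{-21/20}+s^{1/30+3/8-17/12}\big)=O(s^{-1-1/120}).\qedhere
\]
\end{proof}

\begin{lem}\label{lemI3}
We have $I_3=-\k\ip{g\La^{-1}X}{iV_1\bar X}+O(s^{-31/30})$.
\end{lem}

\begin{proof}
Write $N_0(U)_{yy}=DN_0(U)U_{yy}+D^2N_0(U)(U_y,U_y)$. Since $g=g(1-\Pi)$, the second term contributes $O(\k s^{-1/5})$, by \eqref{holder}. In view of \eqref{expand}, and since $V_0$ is real, it remains to estimate
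\[
\k\ip{g\La^{-1}X}{iV_0X}=\frac\k2\ip X{i[g\La^{-1},V_0]X}.
\]
Let $\Phi_n:=\Phi((\La-n)/\d)$. On $\{\La\ge3/2\}$ we have $|\partial_k\La|\approx s^{-1}$ and $|\partial_k^2\La|\le s^{-2}$. Hence $\partial_k\Phi_n$ is supported on a set of measure $O(s\d)$, and $|\partial_k^j\Phi_n|\lesssim(s\d)^{-j}$ for $j=1,2$, uniformly in $n$. Lemma \ref{lemapp}(iv) and \eqref{Vn} give
\[
\|[g,V_0]\|_{L^2\to L^2}\lesssim\k^{3/4}\d^{-1}.
\]
By Lemma \ref{lemapp}(iii), the operator $[\La^{-1},V_0]=-\La^{-1}[\La,V_0]\La^{-1}$ has norm $O(\k^{3/4})$. The term is thus $O(\k^{7/4}\d^{-1})$, and $\k^{7/4}\d^{-1}\le s^{-127/120}$.
\end{proof}

\subsection{The oscillating terms}

\begin{lem}\label{lemosc}
Let $\mu(s,k)$ be real and even in $k$, with $|\mu|\lesssim\d^{-1}$ and $|\mu_s|\lesssim(s\d^2)^{-1}$. Then, up to errors $O(\langle n\rangle|c_n|s^{-31/30})$,
\begin{align*}
\frac d{ds}\big[\k\ip{\mu X}{V_nX}\big]&=-2n\k\ip{\mu X}{iV_nX},\\
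\frac d{ds}\big[\k\ip{\mu X}{V_n\bar X}\big]&=2\k\ip{(\La-n)\mu X}{iV_n\bar X}.
\end{align*}
\end{lem}

\begin{proof}
Recall that $\|X_s+i\La X\|_2\lesssim\k$. By \eqref{Vn} and Lemma \ref{lemapp}(iii),
\[
\partial_s(V_nX)=-i(\La+2n)(V_nX),\qquad\partial_s(V_n\bar X)=i(\La-2n)(V_n\bar X),
\]
up to errors of size $\langle n\rangle|c_n|\k^{3/4}$ in $L^2$. Moreover,
\[
\|\partial_s(\k\mu X)+i\La\k\mu X\|_2\lesssim\k^2\d^{-1}+\k(s\d^2)^{-1}.
\]
The product rule gives the two formulas. The error is $\langle n\rangle|c_n|$ times
\[
O\big(\k^{7/4}\d^{-1}+\k s^{-1/5}\big)=O(s^{-31/30}).\qedhere
\]
\end{proof}

We apply the lemma with $\mu=\alpha$ and with
\[
\mu_n:=\frac\alpha{2(\La-n)}\quad(n\le0),\qquad\mu_1:=\frac{g\La^{-1}}{2(\La-1)},\qquad\mu_n:=\frac{(1-q_n)\alpha}{2(\La-n)}\quad(n\ge2).
\]
These symbols satisfy its hypotheses uniformly in $n$. Indeed, $|\alpha|\lesssim\La^{-1}$ and $|\alpha_s|\lesssim(s\d)^{-1}$, while for $n\ge2$,
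\[
\Big|\frac{1-q_n}{\La-n}\Big|\lesssim\frac1\d,\qquad\Big|\partial_s\frac{1-q_n}{\La-n}\Big|\lesssim\frac{\La}{s\d^2}.
\]
Define the correction
\[
E_c:=-\k\sum_{n\ne0}\frac{\ip{\alpha X}{V_nX}}{2n}+\k\sum_{n\in\mathbb Z}\ip{\mu_nX}{V_n\bar X}-\frac12\ip{Hd\La^{-1}X}{i\bar X}.
\]
Then $|E_c|\lesssim\k\d^{-1}+s^{-1}=o(1)$. The derivative of the last term of $E_c$ is
\[
\ip{HdX}{\bar X}+O\big(\k s^{-1}+s^{-2}\d^{-1}\big).
\]
Lemmas \ref{lemI3} and \ref{lemosc} therefore give
\begin{equation}\label{cancel}
E_c'+I_3+I_4-\ip{HdX}{\bar X}=-\k\sum_{n\ge2}\ip{q_n\alpha X}{iV_n\bar X}+O(s^{-31/30}).
\end{equation}

The remaining sum is the contribution of the parametric resonances. Since $\|V_n\|_\infty\lesssim|c_n|$, it is bounded by
\begin{equation}\label{absorb}
C\k\sum_{n\ge2}|c_n|\,\|q_nX\|_2\le\frac c{s\d}\sum_{n\ge2}\frac{\|q_nX\|_2^2}n+C'\k^2s\d\sum_{n\ge2}nc_n^2 .
\end{equation}
The first term on the right is absorbed by \eqref{I1}. For the second, $\k^2s\d\le s^{-16/15}$.

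\subsection{Conclusion}
The total energy is $E:=\ip{HX}X+Q+E_c$. Combining \eqref{dH}, \eqref{I1}, Lemma \ref{lemres}, \eqref{cancel} and \eqref{absorb}, we obtain
\[
E'(s)+\frac{1-\g}{2s}\|X\|_2^2\lesssim s^{-1-1/120}.
\]
The integral of the right-hand side over $[s_1,\infty)$ is $o(1)$, and $E\ge\frac12\|X\|_2^2+Q-o(1)$. By Proposition \ref{proinit}, $\|U(s_1)\|_{H^2}$ is bounded independently of $A$. Since $\k(s_1)s_1^2\ge1$, so is $E(s_1)$. Integrating in $s$ proves the proposition. \qed

\section{Proof of Proposition \ref{procone}: the region near the light cone}\label{seccone}

Let $\omega(s):=s^{-\g/2}+\mathbf 1_{\{s\ge s_1\}}\|X(s)\|_2$. By Propositions \ref{proinit} and \ref{proen} and by \eqref{nf1},
\[
\|v(s)\|_{H^2}\lesssim s^{1-\g/2}\omega(s),\qquad\int_{s_0}^\infty\omega^2\,\frac{ds}s\lesssim1 .
\]

\subsection{Local energy}
Fix $y_0\in\R$. Let $\chi$ be a translate of a fixed nonnegative cutoff, equal to $1$ on $[y_0-2,y_0+2]$ and supported in $[y_0-3,y_0+3]$. Set $M^2:=\int\chi^6\varrho\,dy$. By \eqref{density},
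\[
(M^2)'\le Cs^{-2}M\|\chi^2v_y\|_2 .
\]
An integration by parts gives
\[
\|\chi^2v_y\|_2^2=-\int\chi^4vv_{yy}\,dy-4\int\chi^3\chi'vv_y\,dy\lesssim M\|v\|_{H^2}.
\]
Hence $(M^{1/2})'\le Cs^{-3/2-\g/4}\omega^{1/2}$ wherever $M>0$.

Let $S:=e^{|y_0|-3}$, and suppose that $S>s_0$. The support property gives $M=0$ for $s\le S$. By H\"older's inequality,
\begin{equation}\label{Mbound}
\sup_{s\ge s_0}M(s)\lesssim S^{-1-\g/2}\Big(\int_S^\infty\omega^2\,\frac{ds}s\Big)^{1/2}.
\end{equation}
If $S\le s_0$, we simply use $M\lesssim1$. This proves the first bound in \eqref{cone}, with an extra factor that tends to zero as $|y_0|\to\infty$.

\subsection{Pointwise bounds}
For $s\le s_1$ we have $\|v_y\|_2\lesssim1$, so $|v(s,y_0)|^2\lesssim M$. This is stronger than the second bound in \eqref{cone}. For $s<e^{|y_0|}$ we have $v(s,y_0)=0$.

Assume now that $s\ge\max(s_1,e^{|y_0|})$, and let $m:=|U(s,y_0)|\lesssim1$. By \eqref{defQ}, the function $|U|^{1+\g}$ is bounded in $C^{1/2}$. Hence $|U|\ge m/2$ on an interval $J\subset[y_0-1,y_0+1]$ of length $|J|\gtrsim m^{2+2\g}$.

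By \eqref{nf1}, either $m\lesssim\k$, or $|\psi|\ge m/4$ on $J$. In the second case Lemma \ref{lemapp}(i) gives
\[
m^{2+\g}\lesssim\|v\|_{L^2(J)}+\|\La^{-1}v_s\|_{L^2(J)}\lesssim M+e^{-s/2}.
\]
In both cases,
\[
|U(s,y_0)|+|v(s,y_0)|\lesssim M^{1/(2+\g)}+s^{-\g}.
\]
Since $s^{-\g}\le e^{-\g|y_0|}$ and $\g>1/2$, the proposition follows from \eqref{Mbound}. \qed

\appendix
\section{Supporting material}\label{app}

\begin{lem}\label{lemapp}
Let $s\ge1$.
\begin{itemize}
\item[(i)] The operators $e^{-\sigma\La}$, $\sigma>0$, and $\La^{-1}$ have nonnegative convolution kernels, of mass at most $e^{-\sigma}$ and $1$ respectively. The kernel of $\La^{-1}$ has mass $O(e^{-s/2})$ outside $[-1,1]$.

\item[(ii)] If $f,w\in H^1$ and $f$ is real-valued, then
\[
|\ip{Lw}{ifw}|\lesssim s^{-2}\|f_y\|_2\|w\|_\infty\|w_y\|_2 .
\]

\item[(iii)] If $V$ is Lipschitz, then $\|[\La,V]\|_{L^2\to L^2}\lesssim s^{-1}\|V_y\|_\infty$.

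\item[(iv)] If the symbol $m(k)$ is a constant plus a function in $C_c^2$, then
\[
\|[m,V]\|_{L^2\to L^2}\lesssim\|V_y\|_\infty\|m'\|_2^{1/2}\|m''\|_2^{1/2}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) We have the subordination formulas
\[
e^{-\sigma\La}=\frac\sigma{2\sqrt\pi}\int_0^\infty\tau^{-3/2}e^{-\sigma^2/4\tau}e^{-\tau\La^2}d\tau,\qquad\La^{-1}=\frac1{\sqrt\pi}\int_0^\infty\tau^{-1/2}e^{-\tau\La^2}d\tau .
\]
The kernel of $e^{-\tau\La^2}$ is a Gaussian of mass at most $e^{-\tau}$. Its mass outside $[-1,1]$ is $O(e^{-\tau-s^2/4\tau})$. The claims follow.

(ii) We have $2\ip{Lw}{ifw}=\ip w{i[\La,f]w}$. Comparing kernels on the Fourier side, one sees that
\[
[\La,f]=\int_0^\infty e^{-\sigma\La}[\La^2,f]e^{-\sigma\La}\,d\sigma,\qquad[\La^2,f]=-s^{-2}(\partial_y\circ f_y+f_y\partial_y).
\]
The bound follows from H\"older's inequality and (i).

(iii) We use the commutator theorem of Calder\'on and Coifman--Meyer \cite{Ca,CM}. It states that if $|\lambda^{(j)}(k)|\le B_j\langle k\rangle^{1-j}$ for all $j\ge0$, then $\|[\lambda,V]\|_{L^2\to L^2}\le C\|V_y\|_\infty$, where $C$ depends on finitely many $B_j$. Apply it to $\lambda(k)=(1+(4s^2)^{-1}+k^2)^{1/2}$ and rescale $y$ by $s$.

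(iv) We may drop the constant. The kernel of the commutator is then bounded by
\[
\|V_y\|_\infty\,\big|(\mathcal F^{-1}m')(y-y')\big| .
\]
Moreover $\|\mathcal F^{-1}m'\|_1\lesssim\|m'\|_2^{1/2}\|m''\|_2^{1/2}$, by the Cauchy--Schwarz inequality and Plancherel's theorem. Young's inequality concludes the proof.
\end{proof}

\end{document}
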